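\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bL}{\mathbf L}
\newcommand{\bP}{\mathbf P}
\newcommand{\bS}{\mathbf S}
\newcommand{\bU}{\mathbf U}
\newcommand{\bF}{\mathbf F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cV}{\mathcal V}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fD}{\mathfrak D}
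\newcommand{\fN}{\mathfrak N}
\newcommand{\fT}{\mathfrak T}
\newcommand{\GamL}{\Gamma\mathrm L}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sub}{Sub}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\chara}{char}
\DeclareMathOperator{\diag}{diag}

\title[Confined subgroups in arbitrary characteristic]{Confined subgroups and the Kazhdan--Margulis theorem in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Kazhdan--Margulis theorem, and weak uniform discreteness of invariant random subgroups, for all semisimple groups without anisotropic factors over non-archimedean local fields and for the full automorphism groups of higher rank Bruhat--Tits buildings. This settles a question of Gelander whose answer was known in good characteristic. We then prove the analogue for these buildings of Margulis' conjecture on infinite volume and infinite injectivity radius, for all discrete groups of automorphisms and in every characteristic. The result extends to products with an arbitrary totally disconnected locally compact group.
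\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}

Let $L$ be a locally compact group and let $\Gamma$ be a discrete subgroup. This paper concerns how far from the identity the nontrivial elements of $\Gamma$ can be pushed by a single conjugation. Two theorems govern this question for real groups. Kazhdan and Margulis \cite{KM} showed that a semisimple Lie group without compact factors has an identity neighborhood which every discrete subgroup meets trivially after conjugation. Fr\k{a}czyk and Gelander \cite{FG}, confirming a conjecture of Margulis, showed that in a center-free simple Lie group of rank at least $2$ every confined discrete subgroup is a lattice. Here $\Gamma$ is \textit{confined} if some compact subset of $L$ contains a nontrivial element of every conjugate of $\Gamma$. \smallskip

Over a $p$-adic field the first theorem is trivial, because small compact open subgroups are torsion-free. In characteristic $p$, every identity neighborhood contains large finite $p$-groups. If such a group lies in the unipotent radical of a rational parabolic subgroup, then one knows in which direction to conjugate it. But it need not do so. For instance, the involutions
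\[
\begin{pmatrix} 1 & t^{n+1} \\ t^n & 1\end{pmatrix} \in \PGL_2(\bF_2(\!(t)\!))
\]
tend to the identity, and none of them lies in a rational Borel subgroup. \smallskip

The geometric form of the problem has a further difficulty. By a \textit{higher rank building} we mean the Bruhat--Tits building $X$ of an absolutely simple group of rank at least $2$ over a non-archimedean local field $k$. Every irreducible, thick, locally finite Euclidean building of dimension at least $3$ is of this kind \cite{Weiss}. In characteristic $p$ the group $\Aut(X)$ is much larger than the algebraic group, since it involves the infinite group $\Aut(k)$, which has small finite subgroups of its own. Our first theorem covers all of these cases.

\begin{theorem}[Theorem~\ref{theorem:km}]\label{theorem:intro-km}
Let $L$ be a finite product of groups, each of which is either the group of rational points of a connected semisimple group without anisotropic factors over a non-archimedean local field, or the automorphism group of a higher rank building.
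\begin{enumerate}
\item There is an identity neighborhood $\Omega\subset L$ such that every discrete subgroup of $L$ has a conjugate meeting $\Omega$ trivially.
\item For every $\varepsilon>0$ there is an identity neighborhood $\Omega_\varepsilon\subset L$ such that every conjugation-invariant probability measure $\nu$ on the discrete subgroups of $L$ satisfies $\nu\{\Gamma:\Gamma\cap\Omega_\varepsilon\neq 1\}<\varepsilon$.
\end{enumerate}
In particular, the covolumes of lattices in $L$ are bounded away from $0$.
\end{theorem}

Property (2) is called \textit{weak uniform discreteness}. Gelander proved it for real groups and asked whether it holds for simply connected simple groups in positive characteristic \cite[Question 4.3]{Gel}. Gelander, Levit and Margulis \cite{GLM} proved (1) and (2), in an effective form, for simply connected groups in good characteristic. Earlier results of type (1) concern rank one groups \cite{Rag,Lub} and lattices in simply connected Chevalley groups \cite{SG}. Theorem~\ref{theorem:intro-km} removes the restrictions on the characteristic and on the isogeny type, and it allows field automorphisms. As in \cite{GLM}, it comes from a contraction inequality, Theorem~\ref{theorem:contraction}. That inequality is also the main input for the next result.

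\begin{theorem}[Corollary~\ref{cor:radius}]\label{theorem:intro-radius}
Let $X$ be a higher rank building and let $\Gamma\subset\Aut(X)$ be a discrete subgroup of infinite covolume. For every $R>0$ there is a vertex $x\in X$ such that $d(x,\gamma x)>R$ for all $\gamma\in\Gamma-\{1\}$.
\end{theorem}

Fr\k{a}czyk and Gelander remark in the introduction of \cite{FG} that their proofs adapt to analytic groups over non-archimedean fields. In positive characteristic their method needs the inequality of \cite{GLM}, so it is subject to the hypotheses above. For subgroups of lattices in algebraic groups, closely related results hold in all characteristics by \cite{BBH}. The new cases of Theorem~\ref{theorem:intro-radius} are therefore those of positive characteristic in which $\Gamma$ is arbitrary: it may contain torsion of the kinds described above, and it is not assumed to be linear. \smallskip

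In fact we prove that finitely many cosets of $\Gamma$ can be pushed to infinity at the same time. This gives the following theorem on products.

\begin{theorem}[Theorem~\ref{theorem:product}]\label{theorem:intro-product}
Let $X$ be a higher rank building, let $A'$ be a totally disconnected locally compact group, and let $\Gamma\subset\Aut(X)\times A'$ be a discrete subgroup with dense projection to $A'$. Exactly one of the following holds.
\begin{enumerate}
\item $\Gamma$ is a lattice.
\item For every compact $K\subset\Aut(X)\times A'$ there is $g\in\Aut(X)$ with $g\Gamma g^{-1}\cap K\subset\Gamma\cap A'$.
\end{enumerate}
\end{theorem}

The density assumption is only a normalization, as one may replace $A'$ by the closure of the projection. The group $\Gamma\cap A'$ is discrete and normal in $A'$, so it is often trivial. For semisimple groups we obtain the following statement.

\begin{cor}[Corollary~\ref{cor:semisimple}]\label{cor:intro-semisimple}
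Let $L=\prod_{i=1}^\ell\bL_i(k_i)$, where $\bL_i$ is a connected, isotropic, almost simple group over a non-archimedean local field $k_i$, and suppose $\rk_{k_1}\bL_1\geq 2$. Let $\Gamma\subset L$ be a discrete subgroup with dense projection to $\prod_{i\geq 2}\bL_i(k_i)$. If $\Gamma$ is not a lattice, then for every compact $K\subset L$ some conjugate of $\Gamma$ meets $K$ only in central elements.
\end{cor}

When rank one factors are present, the corresponding theorems on discrete subgroups of real semisimple groups in \cite{FG} and \cite{BGL} impose conditions on all limits of conjugates of $\Gamma$. Corollary~\ref{cor:intro-semisimple} imposes none, and to our knowledge it is new even for $p$-adic groups. On the other hand, \cite{BGL} allows every factor to have rank one, a case which we do not treat.

\subsection{Outline of the proof}

An automorphism close to the identity is approximated by a first-order operator $F+\epsilon\, t\frac{d}{dt}$ on a suitable representation. These operators form a finite-dimensional vector space. The operators arising from a finite $p$-group are simultaneously triangular, but the flag which they preserve has no a priori relation to a parabolic subgroup. We degenerate their linear part to a subspace stable under a Borel subgroup, where a root computation shows that it is transverse to the directions contracted by a regular element. Transversality is an open condition, so a random conjugation does not significantly shrink any element. It also expands the boundedly many shortest elements, and this gives the contraction inequality. For simply connected groups over local fields, Gille \cite{Gille} showed that finite $p$-subgroups do lie in rational parabolic subgroups; we do not use this. The passage from a contraction inequality to recurrence follows \cite{EM} and \cite{GLM}. \smallskip

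For Theorem~\ref{theorem:intro-radius} we follow \cite{FG} in studying stationary limits of random conjugates of $\Gamma$. There are four steps.
\begin{enumerate}
\item The limit is almost surely discrete, by the contraction inequality.
\item By property (T), $\Gamma$ fixes a point in a compact $\Aut(X)$-space with no invariant measure. So does every limit of its conjugates.
\item By the Nevo--Zimmer theorem, in the form proved in \cite{BBH}, the limit almost surely fixes a point at infinity.
\item A recurrence argument shows that the limit is trivial.
\end{enumerate}
Step (4) is a geometric version of an argument in \cite{FG}. Steps (2) and (3) take the place of the Stuck--Zimmer theorem and local rigidity. They are modeled on the amenability half of Margulis' normal subgroup theorem \cite{Mar} and on the use of the Nevo--Zimmer theorem in \cite{BH}.

\subsection{Notation and conventions}

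Throughout, $k$ is a non-archimedean local field with ring of integers $\cO$, uniformizer $t$ and residue field $\bF_q$, and $|t|=q^{-1}$. Logarithms are to the base $q$. We write $g\cdot x=gxg^{-1}$ for conjugation of group elements, subsets and operators. \smallskip

For a second countable locally compact group $A$, we let $\Cl(A)$ be the compact metrizable space of closed subsets of $A$ with the Chabauty topology, and $\Sub(A)$ the closed subspace of subgroups. Meeting a given open set is an open condition on $\Cl(A)$, and meeting a given compact set is a closed condition. A measure $\nu$ is \textit{$\mu$-stationary} if $\mu*\nu=\nu$.

\section{Some results on automorphisms of buildings}

In this section we fix the groups to be studied and choose a representation in which to measure the size of their elements. The adjoint representation serves except in one family of cases.

\subsection{The groups $G$ and $A$}

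Let $\bG$ be an adjoint, absolutely simple, isotropic $k$-group, with Lie algebra $\fg$, simply connected cover $\widetilde\bG$ and building $X$. Let $G$ be the image of $\widetilde\bG(k)$ in $\bG(k)$. Then $G$ is abstractly simple and Zariski dense, it is closed, normal and cocompact in $\bG(k)$, and it has property (T) if $\rk_k\bG\geq 2$ \cite[I.1.5.6, I.2.3.1, III.5.3]{Mar}. Put
\[
A=\Aut(X)\ \text{ if }\rk_k\bG\geq 2,\qquad A=\bG(k)\ \text{ if }\rk_k\bG=1.
\]

For a $k$-vector space $V$ with a basis, let $\GamL(V)=\GL(V)\rtimes\Aut(k)$ be the group of semilinear automorphisms, where $\Aut(k)$ has its profinite topology. If $\rk_k\bG\geq 2$, then by theorems of Tits and Borel--Tits, $A$ is the group of semilinear automorphisms of $\bG$; see \cite[Prop.\ 9.1]{BCL}. The differentials of these automorphisms form a closed subgroup of $\GamL(\fg)$. Vertex stabilizers are open in the resulting topology, since they are normalizers of compact open subgroups of $G$. By the open mapping theorem, this topology is therefore the usual one on $\Aut(X)$. \smallskip

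In every rank, $G$ is a closed, normal, cocompact subgroup of $A$ with trivial centralizer. If a subgroup $N\subset A$ is normalized by $G$, then $[N,G]\subset N\cap G$. Since $G$ is simple, it follows that
\begin{equation}\label{eq:monolith}
\text{a subgroup of $A$ normalized by $G$ either contains $G$ or is trivial.}
\end{equation}

Fix a maximal split torus $\bS\subset\widetilde\bG$ and a special vertex $o$ in its apartment. Fix opposite minimal parabolic $k$-subgroups $\bP,\bP^-\subset\bG$ containing the image of $\bS$, and let $\bU$ be the unipotent radical of $\bP$. Put $P=G\cap\bP(k)$, $P^-=G\cap\bP^-(k)$ and $U=\bU(k)\subset G$. The sets $P^-U$ and $UP^-$ are dense in $G$. Let $\fc$ be the closed chamber at infinity fixed by $P$, and let $m_o$ be the Haar probability measure on $G_o$. \smallskip

For a nonzero dominant cocharacter $\xi$ of $\bS$, let $a_\xi\in G$ be the image of $\xi(t^{-1})$. The vertices $a_\xi^n o$ ($n\in\mathbf Z$) lie on a geodesic line. We denote its forward endpoint by $\eta_\xi\in\fc$ and its backward endpoint, which is fixed by $P^-$, by $\eta_\xi^-$. Finally, fix a regular dominant cocharacter $\lambda$ of $\bS$ which is conjugate to its inverse under the Weyl group, and put $a=a_\lambda$.

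\subsection{A semilinear representation}

\begin{lemma}\label{lemma:representation}
There is a subspace $E\subset\fg$, stable under $A$ and under $\bG$, with the following properties. Let $\bH$ be the image of $\bG$ in $\GL(E)$.
\begin{enumerate}
\item\label{item:coroots} The map $\bG\to\bH$ is an isogeny, and every coroot of $\bH_{\overline k}$ has nonzero differential.
\item\label{item:embedding} The map $A\to\GamL(E)$ is a closed embedding.
\item\label{item:differential} If $\rk_k\bG\geq 2$, then $\Lie\bU$ acts nontrivially on $E$.
\item\label{item:schur} Every $\bG$-equivariant linear endomorphism of $E$ or of $\fg$ is a scalar.
\end{enumerate}
\end{lemma}

\begin{proof}
Call $\bG$ \textit{exceptional} if $\chara k=2$ and $\bG$ has absolute type $\mathrm B_n$ with $n\geq 1$ (this includes $\mathrm A_1$ and $\mathrm C_2$). If $\bG$ is not exceptional, take $E=\fg$, so that $\bH\cong\bG$. The differential of $\alpha^\vee$ acts on the root space $\fg_\beta$ by $\langle\beta,\alpha^\vee\rangle$. This is nonzero for $\beta=\alpha$ if $\chara k\neq 2$. Outside type $\mathrm B_n$, every root $\alpha$ admits a root $\beta$ with $\langle\beta,\alpha^\vee\rangle=1$. So (\ref{item:coroots}) holds, and (\ref{item:differential}) is clear. \smallskip

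If $\bG$ is exceptional, then it becomes $\SO_{2n+1}$ over a separable closure of $k$. There let $E$ be the span of the short root spaces. Any two short root vectors commute, and Chevalley's formulas show that $E$ is a submodule. It is thus independent of the maximal torus, so it descends to $k$ and is stable under $A$. Its weights $\pm\varepsilon_i$ form one Weyl orbit, so it is the simple module of dimension $2n$, and $\bG\to\bH$ is the inseparable isogeny $\SO_{2n+1}\to\Sp_{2n}$. Since $\Sp_{2n}$ is simply connected, (\ref{item:coroots}) holds. If $n\geq 2$, the root space of the highest root $\varepsilon_1+\varepsilon_2$ lies in $\Lie\bU$ and carries $\fg_{-\varepsilon_2}$ onto $\fg_{\varepsilon_1}$. This gives (\ref{item:differential}). \smallskip

The map in (\ref{item:embedding}) is continuous, and it is injective by \eqref{eq:monolith}. It is proper because its restriction to the cocompact subgroup $G$ is proper. \smallskip

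For (\ref{item:schur}) it remains to treat $\fg$, and we can work over $\overline k$. After subtracting a scalar, an equivariant endomorphism kills the highest root space. The submodule generated by this space contains every root space: long roots are conjugate, and every short root has the form $\alpha+\beta$ with $\alpha$ long and structure constant $\pm1$. Hence the image of the endomorphism is a submodule whose only weight is $0$. Such a submodule lies in the center of $\fg$, which is zero because $\bG$ is adjoint.
\end{proof}

\section{Elements near the identity}

In this section we linearize the conjugation action of $G$ near the identity of $A$. We then describe the linear spaces which arise from small finite subgroups.

\subsection{First-order operators}

Fix a basis of $\fg$ which consists of eigenvectors for $\lambda$ and contains a basis of $E$. In what follows $V$ denotes either $E$ or $\fg$, with the maximum norm. For an additive map $D\colon V\to V$ put $\|D\|=\sup_{v\neq0}\|Dv\|/\|v\|$. The additive maps of finite norm form a normed ring, and a $k$-vector space under left multiplication by scalars. Conjugation by an element of $\GL(V)$ is $k$-linear on this space. \smallskip

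For $\gamma\in\GamL(V)$ put $|\gamma|_V=\|\gamma-1\|$. Then $|\gamma|_E\leq|\gamma|_\fg$ for $\gamma\in A$. For $g\in G$ let $\kappa(g)=\|g\|\,\|g^{-1}\|$, computed on $\fg$. We have
\begin{equation}\label{eq:distortion}
\kappa(g)^{-1}|\gamma|_V\leq|g\cdot\gamma|_V\leq\kappa(g)|\gamma|_V.
\end{equation}

If $k=\bF_q(\!(t)\!)$, let $\partial=t\frac{d}{dt}$ act on the coordinates of $V$. Define
\[
\fD_V=\begin{cases}\End_k(V)\oplus k\partial&\text{if $\chara k>0$ and $\rk_k\bG\geq2$,}\\ \End_k(V)&\text{otherwise.}\end{cases}
\]
We have $\|F+\epsilon\partial\|=\max(\|F\|,|\epsilon|)$ for $F\in\End_k(V)$ and $\epsilon\in k$. The space $\fD_V$ is stable under conjugation by $\GL(V)$, because $g\cdot\partial=\partial-\partial(g)g^{-1}$.

\begin{lemma}\label{lemma:linearization}
Let $k=\bF_q(\!(t)\!)$, let $\gamma=M\sigma\in\GamL(V)$ satisfy $|\gamma|_V<1$, and write $\sigma(t)=(1+\epsilon)t$. Then $\sigma$ is trivial on $\bF_q$, and
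\[
|\gamma|_V=\max(\|M-1\|,|\epsilon|),\qquad \|(\gamma-1)-(M-1+\epsilon\partial)\|\leq|\gamma|_V^2.
\]
\end{lemma}

\begin{proof}
Applying $\gamma-1$ to basis vectors gives $\|M-1\|\leq|\gamma|_V$. Applying it to their multiples then gives $|\sigma(x)-x|\leq|\gamma|_V|x|$ for all $x\in k$. So $\sigma$ is trivial on $\bF_q$ and $|\epsilon|\leq|\gamma|_V$. For every $n\in\mathbf Z$ we have $|(1+\epsilon)^n-1-n\epsilon|\leq|\epsilon|^2$, whence $\|\sigma-1-\epsilon\partial\|\leq|\epsilon|^2$. Both formulas now follow from $\gamma-1=(M-1)+(\sigma-1)+(M-1)(\sigma-1)$.
\end{proof}

If $\chara k=0$ then $\Aut(k)$ is finite, and the beginning of this proof shows that $\gamma$ is linear when $|\gamma|_V$ is small. So in every case, if $\gamma\in A$ is close to $1$, then $|\gamma|_V\in|k|$ and $\gamma-1$ lies within $|\gamma|_V^2$ of $\fD_V$. The sets
\[
A_V(r)=\{\gamma\in A:|\gamma|_V\leq r\},\qquad 0<r<1,
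\]
are compact open subgroups acting isometrically on $V$, and they form a basis of identity neighborhoods. They are pro-$p$ if $\chara k=p>0$, and they are torsion-free for small $r$ if $\chara k=0$. \smallskip

Decompose $\fD_V=\fD_V^+\oplus\fD_V^0\oplus\fD_V^-$ according to the sign of the $\lambda$-weight on $\End_k(V)$, placing $k\partial$ in $\fD_V^0$. This decomposition is orthogonal for the norm, and we write $D=D^++D^0+D^-$. The operator $a\cdot\partial-\partial$ is a diagonal matrix with entries in the prime field, so $a$ preserves $\fD^0_V$ and acts isometrically on it. Therefore $\|a\cdot D\|\leq\|D\|$ when $D^+=0$, and for all $D$ and all $n\geq0$ we have
\begin{equation}\label{eq:expansion}
\|a^n\cdot D\|\geq\max(q^n\|D^+\|,\|D^0\|).
\end{equation}

\begin{lemma}\label{lemma:scalar}
If $D\in\fD_V$ satisfies $(u\cdot D)^+=0$ for all $u\in U$, then $D$ is a scalar.
\end{lemma}

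\begin{proof}
The space $\fD_V^0\oplus\fD_V^-$ is stable under $P^-$, and $P^-U$ is dense in $G$. Hence the span $J$ of $G\cdot D$ lies in $\fD_V^0\oplus\fD_V^-$, and $a$ acts on $J$ with norm at most $1$. Its determinant on $J$ is $1$ because $G$ is perfect, so it acts isometrically. For $u\in U$ we have $a^{-n}ua^n\to1$, and it follows that $U$ acts trivially on $J$. Since $G$ is simple, $D$ commutes with $G$. If $D$ is linear, we conclude by Zariski density and Lemma~\ref{lemma:representation}(\ref{item:schur}). \smallskip

Suppose that $D=F+\epsilon\partial$ with $\epsilon\neq0$, so that $\chara k=p>0$ and $\rk_k\bG\geq2$. Identify the variety $\bU$ with an affine space, and let $u(x)$ be the polynomial matrix by which the point $x=(x_1,\dots,x_m)$ acts on $V$. Let $u^\partial$ be obtained by applying $\partial$ to its coefficients, and let $u_j$ be its partial derivative in $x_j$. Since $D$ commutes with $u(x)$, we have
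\[
[F,u(x)]+\epsilon\, u^\partial(x)+\epsilon\sum_j u_j(x)\,\partial(x_j)=0\qquad\text{for all }x\in k^m.
\]
The last sum vanishes on the Zariski dense set where all $x_j$ are $p$th powers. So the polynomial $[F,u]+\epsilon u^\partial$ is zero. Then $u_j$ vanishes on the Zariski dense set where $x_j$ is the only coordinate which is not a $p$th power. Thus every $u_j$ is zero, contradicting Lemma~\ref{lemma:representation}(\ref{item:differential}).
\end{proof}

Fix a compact open subgroup $U_0\subset U\cap G_o$ which acts isometrically on $\fg$, and let $du$ be its Haar probability measure.

\begin{lemma}\label{lemma:sublevel}
Let $(f_y)$ be a family of maps from $U$ to a finite-dimensional normed $k$-vector space, indexed by a compact space. Suppose that $f_y(u)$ is a polynomial of bounded degree in the matrix entries of $u$ acting on $\fD_V$, with coefficients continuous in $y$, and that no $f_y$ is identically zero. Then there are $C,\alpha>0$ such that, for all $y$ and all $\varepsilon>0$, the set $\{u\in U_0:\|f_y(u)\|\leq\varepsilon\}$ has measure at most $C\varepsilon^\alpha$. In particular, $\int_{U_0}\log\|f_y(u)\|\,du$ is bounded below independently of $y$.
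\end{lemma}

\begin{proof}
Identify $U$ with $k^m$ as above, so that Haar measure becomes additive Haar measure. The matrix entries in question are polynomials in the $x_j$ and, in characteristic $p$, the $\partial(x_j)$. In the latter case we write uniquely $x_j=\sum_{i=0}^{p-1}t^iz_{ij}^p$, so that $\partial(x_j)=\sum_i i\,t^iz_{ij}^p$. This substitution is an isomorphism of topological groups $k^{pm}\to k^m$. Thus in suitable coordinates the $f_y$ are nonzero polynomials of bounded degree. By compactness, their suprema over a fixed ball containing $U_0$ are bounded below. The claim is now the standard sublevel estimate \cite{KT}: if $f\neq0$ is a polynomial of bounded degree, the proportion of a ball $B$ on which $|f|\leq\varepsilon\sup_B|f|$ is $O(\varepsilon^\alpha)$, with constants depending only on the degree and the number of variables.
\end{proof}

\subsection{Admissible subspaces}

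In this subsection $\chara k=p>0$. Put $d=\dim E$ and $\fh=\Lie\bH\subset\End_k(E)$. Let $\fN$ be the space of strictly upper triangular $d\times d$ matrices. For $b\in\GL_d(\cO)$ and a diagonal matrix $\Delta$ with entries in $\bF_p$, put
\[
\fT(b,\Delta)=b\cdot\big(\fN+k(\partial+\Delta)\big).
\]
The linear operators in $\fT(b,\Delta)$ are those of $b\cdot\fN$, so they are nilpotent. Put also
\[
\fm=\{D\in\fD_E:D-g\cdot D\in\fh\text{ for all }g\in G\}.
\]

\begin{definition}
A nonzero subspace $W\subset\fD_E$ is \textit{admissible} if $W\subset\fm\cap\fT(b,\Delta)$ for some $b$ and $\Delta$.
\end{definition}

The admissible subspaces of a given dimension form a compact subset of the Grassmannian. None of them contains a nonzero scalar.

\begin{lemma}\label{lemma:limits}
Let $\Gamma_j$ be discrete subgroups of $A$, and let $c_j\in k^\times$ tend to $0$. After passing to a subsequence, there are $b$ and $\Delta$ with the following property. If $\gamma_j\in\Gamma_j$ and the operators $c_j^{-1}(\gamma_j-1)$ on $E$ converge in norm to $D$, then $D\in\fm\cap\fT(b,\Delta)$.
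\end{lemma}

\begin{proof}
The group $\Phi_j=\Gamma_j\cap A_E(q^{-1})$ is a finite $p$-group. It therefore fixes a nonzero vector in every nonzero $\bF_p$-vector space on which it acts. The $k$-line spanned by a fixed vector of $E$ is stable under $\Phi_j$. By induction there is a basis $v_1,\dots,v_d$ of $E$ such that $\Phi_j$ fixes $v_i$ modulo the span of $v_1,\dots,v_{i-1}$. \smallskip

Choose a basis of $\cO^d$ adapted to this flag, and let $b_j\in\GL_d(\cO)$ be its matrix. After scaling by units, its $i$th vector is congruent to $t^{n_i}v_i$ modulo the preceding vectors, for some $n_i\in\mathbf Z$. Let $\Delta_j$ be the reduction of $\diag(n_1,\dots,n_d)$ modulo $p$. If $\gamma\in\Phi_j$ has field automorphism $\sigma$, with $\sigma(t)=(1+\epsilon)t$, then $b_j^{-1}\gamma b_j=M\sigma$, where $M$ is upper triangular with diagonal entries $(1+\epsilon)^{n_i}$. By Lemma~\ref{lemma:linearization}, $\gamma-1$ lies within $|\gamma|_E^2$ of $\fT(b_j,\Delta_j)$. Pass to a subsequence along which $b_j\to b$ and $\Delta_j=\Delta$. Since $|\gamma_j|_E=O(|c_j|)$, every limit $D$ as in the statement lies in $\fT(b,\Delta)$ and in $\fD_E$. \smallskip

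Finally let $g\in G$, and put $h_j=\gamma_jg\gamma_j^{-1}g^{-1}\in G$. As operators on $E$,
\[
c_j^{-1}(h_j-1)=c_j^{-1}\big((\gamma_j-1)g-g(\gamma_j-1)\big)\gamma_j^{-1}g^{-1}\longrightarrow D-g\cdot D.
\]
The $h_j$ act through points of $\bH(k)$ tending to $1$, so this limit lies in $\fh$. Thus $D\in\fm$.
\end{proof}

\begin{lemma}\label{lemma:transverse}
If $W$ is admissible, then $(u\cdot W)\cap\fD_E^-=0$ for some $u\in U$.
\end{lemma}

\begin{proof}
The space $\fD_E^-$ consists of linear operators, so we can replace $W$ by $W\cap\End_k(E)$ and $\fm$ by $\fm'=\fm\cap\End_k(E)$. By Zariski density, $\fm'$ is an $\bH$-module containing $\fh$, and $\bH$ acts trivially on $\fm'/\fh$. Extend scalars to $\overline k$. Choose a maximal torus of $\bH$ containing the image of $\lambda$, and a Borel subgroup $\mathbf B$ containing this torus for which $\lambda$ is dominant. The weight spaces of $\fm'$ of nonzero weight are exactly the root spaces of $\fh$. \smallskip

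The closure of the $\bH$-orbit of $W$ in the Grassmannian of $\fm'$ is complete, so it contains a point $W_0$ fixed by $\mathbf B$. Since $W$ consists of nilpotent operators, so does $W_0$. Suppose that $W_0\cap\fD_E^-\neq0$. Then $W_0$ contains the root space $\fh_{-\alpha}$ for some positive root $\alpha$, and hence it contains $[\fh_\alpha,\fh_{-\alpha}]$. By Lemma~\ref{lemma:representation}(\ref{item:coroots}), the latter is spanned by a nonzero diagonalizable operator. This is a contradiction, so $W_0\cap\fD_E^-=0$. \smallskip

It follows that the Zariski open set $\{g\in\bG:(g\cdot W)\cap\fD_E^-=0\}$ is nonempty. It meets the big cell $\bP^-\bU$ and is stable under left multiplication by $\bP^-$, so it meets $\bU$. Finally, $U$ is Zariski dense in $\bU$.
\end{proof}

\begin{example}
Let $\bG=\PGL_2$ in characteristic $2$. The two root spaces span a $\bG$-stable subspace of $\fg$ which acts on $\fg$ by simultaneously strictly triangular operators. No conjugate of this subspace is transverse to the negative root space. So Lemma~\ref{lemma:transverse} would be false with $\fg$ in place of $E$.
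\end{example}

\section{The discreteness radius}

In this section we prove the contraction inequalities and deduce Theorem~\ref{theorem:intro-km}. For a discrete subgroup $\Gamma\subset A$ and a left coset $\Theta\neq\Gamma$ of $\Gamma$ in $A$, put
\[
s(\Gamma)=\min\Big(1,\inf_{\gamma\in\Gamma-\{1\}}|\gamma|_E\Big),\qquad s'(\Theta)=\min\Big(1,\inf_{\theta\in\Theta}|\theta|_\fg\Big).
\]
Both numbers are positive. By \eqref{eq:distortion}, conjugation by $g\in G$ changes each of them by a factor of at most $\kappa(g)$.

\subsection{The contraction inequalities}

\begin{prop}\label{prop:drift}
Let $N>0$. For every sufficiently large $n$ there is $r_0>0$ with the following properties.
\begin{enumerate}
\item\label{item:drift-group} If $\Gamma\subset A$ is a discrete subgroup and $s(\Gamma)\leq r_0$, then
\[
\int_{U_0}\log\frac{s(a^nu\cdot\Gamma)}{s(\Gamma)}\,du\geq N.
\]
\item\label{item:drift-element} If $\theta\in A$ and $0<|\theta|_\fg\leq r_0$, then
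\[
\int_{U_0}\log\frac{|a^nu\cdot\theta|_\fg}{|\theta|_\fg}\,du\geq N.
\]
\end{enumerate}
\end{prop}

\begin{proof}
We begin with (\ref{item:drift-element}). The elements of $\fD_\fg$ of norm $1$ which are derivations of the Lie ring $\fg$ form a compact set containing no scalar. By Lemmas~\ref{lemma:scalar} and \ref{lemma:sublevel}, there is $C_1$ such that $\int\log\|(u\cdot D)^+\|\,du\geq-C_1$ for all such $D$. Let $n>N+C_1$, and suppose that the inequality in (\ref{item:drift-element}) fails along a sequence $\theta_j\to1$. Choose $c_j\in k$ with $|c_j|=|\theta_j|_\fg$. Along a subsequence, $c_j^{-1}(\theta_j-1)$ converges to some $D\in\fD_\fg$ of norm $1$. It is a derivation, because each $\theta_j$ preserves the bracket. The integrands converge uniformly to $\log\|a^nu\cdot D\|$, whose integral is at least $n-C_1>N$ by \eqref{eq:expansion}. This is a contradiction. \smallskip

If $\chara k=0$, then $s$ is bounded below and (\ref{item:drift-group}) is vacuous for small $r_0$. So assume $\chara k>0$. We first prove a linear version of (\ref{item:drift-group}). Let $W$ be admissible, with orthonormal basis $D_1,\dots,D_e$, and let $\pi$ be the projection of $\fD_E$ onto $\fD_E^+\oplus\fD_E^0$. Put
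\[
\phi_W(u)=\|\pi(u\cdot D_1)\wedge\dots\wedge\pi(u\cdot D_e)\|.
\]
For $u\in U_0$ the map $D\mapsto\pi(u\cdot D)$ has norm at most $1$. By the theory of elementary divisors, $\phi_W(u)\leq1$ and $\|\pi(u\cdot D)\|\geq\phi_W(u)\|D\|$ for $D\in W$. Hence \eqref{eq:expansion} gives
\begin{equation}\label{eq:no-loss}
\|a^nu\cdot D\|\geq\phi_W(u)\|D\|\qquad(D\in W,\ u\in U_0,\ n\geq0).
\end{equation}
By Lemmas~\ref{lemma:transverse} and \ref{lemma:sublevel}, we have $\int\log\phi_W\,du\geq-C_2$ with $C_2\geq0$ independent of $W$. \smallskip

Choose an integer $m>2(N+C_2)$ and put $M=q^{(m+1)\dim\fD_E}$. By Lemmas~\ref{lemma:scalar} and \ref{lemma:sublevel}, there is $l\geq0$ such that for every $D$ in an admissible subspace, the inequality $\|(u\cdot D)^+\|\geq q^{-l}\|D\|$ holds outside a subset of $U_0$ of measure at most $1/(2M)$. Let $n\geq m+l$. \smallskip

Let $\Lambda\subset W$ be a finite set containing $0$ whose distinct points are at distance at least $1$, and put
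\[
\psi_\Lambda(u)=\min\Big(q^m,\min_{D\in\Lambda-\{0\}}\|a^nu\cdot D\|\Big).
\]
By \eqref{eq:no-loss}, $\psi_\Lambda\geq\phi_W$ everywhere on $U_0$. At most $M$ points of $\Lambda$ have norm at most $q^m$. So for $u$ in a set of measure at least $1/2$, every nonzero one among them satisfies $\|a^nu\cdot D\|\geq q^{n-l}\geq q^m$. The remaining points satisfy $\|a^nu\cdot D\|\geq q^m\phi_W(u)$ by \eqref{eq:no-loss}. Thus $\psi_\Lambda\geq q^m\phi_W$ on a set of measure at least $1/2$, and
\begin{equation}\label{eq:linear-drift}
\int_{U_0}\log\psi_\Lambda\,du\geq m/2-C_2>N.
\end{equation}

Now suppose that the inequality in (\ref{item:drift-group}) fails, for this $n$, along a sequence $\Gamma_j$ with $s_j=s(\Gamma_j)\to0$. Choose $c_j\in k$ with $|c_j|=s_j$, put $R=q^m\kappa(a^n)$, and let
\[
\Lambda_j=\{c_j^{-1}(\gamma-1):\gamma\in\Gamma_j,\ |\gamma|_E\leq Rs_j\}.
\]
For large $j$ the elements $\gamma$ occurring here are isometries of $E$, so $\|\gamma-\gamma'\|=|\gamma^{-1}\gamma'|_E\geq s_j$ for $\gamma\neq\gamma'$. Hence distinct points of $\Lambda_j$ are at distance at least $1$. They have norm at most $R$, and they lie within $R^2s_j$ of the finite-dimensional space $\fD_E$. After passing to a subsequence, the $\Lambda_j$ therefore have constant cardinality and converge point by point to a finite set $\Lambda$. Its distinct points are at distance at least $1$, and its span is admissible by Lemma~\ref{lemma:limits}. \smallskip

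If $|\gamma|_E>Rs_j$, then $|a^nu\cdot\gamma|_E>q^ms_j$ by \eqref{eq:distortion}. So for large $j$ we have $s(a^nu\cdot\Gamma_j)/s_j\geq\psi_{\Lambda_j}(u)$, with $\psi_{\Lambda_j}$ defined by the same formula as $\psi_\Lambda$. The functions $\log\psi_{\Lambda_j}$ converge uniformly to $\log\psi_\Lambda$, so \eqref{eq:linear-drift} gives a contradiction.
\end{proof}

\begin{theorem}\label{theorem:contraction}
There are constants $\delta>0$, $0<c<1$ and $C>0$, and a symmetric, compactly supported, bi-$G_o$-invariant probability measure $\mu$ on $G$ whose support generates $G$, such that
\begin{align}
\int s(g\cdot\Gamma)^{-\delta}\,d\mu(g)&\leq c\,s(\Gamma)^{-\delta}+C,\label{eq:contraction-group}\\
\int s'(g\cdot\Theta)^{-\delta}\,d\mu(g)&\leq c\,s'(\Theta)^{-\delta}+C\,s(\Gamma)^{-\delta}\label{eq:contraction-coset}
\end{align}
for every discrete subgroup $\Gamma\subset A$ and every left coset $\Theta\neq\Gamma$ of $\Gamma$.
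\end{theorem}

\begin{proof}
Let $\kappa_0$ be the maximum of $\kappa$ on $G_o$. Apply Proposition~\ref{prop:drift} with $N=1+2\log\kappa_0$, and put $\mu=m_o*\delta_{a^n}*m_o$ and $r_1=r_0/\kappa_0$. The measure $\mu$ is symmetric because $a^{-1}$ is $G_o$-conjugate to $a$. Its support generates $G$ because $G_o$ is a maximal subgroup. Let $\kappa_1$ be the maximum of $\kappa$ on this support. \smallskip

The measure $\mu$ is the law of $g_1a^nug_2$, where $g_1,g_2\in G_o$ and $u\in U_0$ are independent and Haar distributed. So if $s(\Gamma)\leq r_1$, the function $f(g)=\log(s(g\cdot\Gamma)/s(\Gamma))$ has mean at least $1$, and $|f|\leq\log\kappa_1$. Since $e^{-x}\leq1-x+x^2$ for $|x|\leq1$, there are $\delta>0$ and $c<1$, depending only on $\kappa_1$ and $q$, with $\int q^{-\delta f}d\mu\leq c$. This proves \eqref{eq:contraction-group} when $s(\Gamma)\leq r_1$. Otherwise its left side is at most $(\kappa_1/r_1)^\delta$. The same argument gives
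\begin{equation}\label{eq:contraction-element}
\int|g\cdot\theta|_\fg^{-\delta}\,d\mu(g)\leq c\,|\theta|_\fg^{-\delta}\qquad(0<|\theta|_\fg\leq r_1).
\end{equation}

Fix $0<\varepsilon<\min(r_1,\kappa_1^{-2})$. If $s'(\Theta)>\varepsilon s(\Gamma)$, the left side of \eqref{eq:contraction-coset} is at most $(\kappa_1/\varepsilon)^\delta s(\Gamma)^{-\delta}$. Otherwise choose $\theta\in\Theta$ with $|\theta|_\fg=s'(\Theta)$. Any other $\theta'\in\Theta$ satisfies
\[
s(\Gamma)\leq|\theta^{-1}\theta'|_E\leq|\theta^{-1}\theta'|_\fg\leq\max(|\theta|_\fg,|\theta'|_\fg),
\]
so $|\theta'|_\fg\geq s(\Gamma)>\kappa_1^2|\theta|_\fg$. Hence $s'(g\cdot\Theta)=|g\cdot\theta|_\fg$ for all $g$ in the support of $\mu$, and \eqref{eq:contraction-element} applies.
\end{proof}

We keep this measure $\mu$ for the rest of the paper. Put $B=C/(1-c)$. Iterating the two inequalities gives
\begin{equation}\label{eq:iterated}
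\int s(g\cdot\Gamma)^{-\delta}\,d\mu^{*i}(g)\leq c^is(\Gamma)^{-\delta}+B,\qquad \sup_{i\geq0}\int s'(g\cdot\Theta)^{-\delta}\,d\mu^{*i}(g)<\infty.
\end{equation}

\subsection{The Kazhdan--Margulis theorem}

\begin{cor}\label{cor:effective}
Every discrete subgroup of $A$ has a $G$-conjugate $\Gamma$ with $s(\Gamma)\geq(2B)^{-1/\delta}$. Every $\mu$-stationary probability measure $\nu$ on the discrete subgroups of $A$ satisfies $\nu\{\Gamma:s(\Gamma)\leq r\}\leq Br^\delta$ for all $r>0$.
\end{cor}

\begin{proof}
The first claim follows from \eqref{eq:iterated} with $i$ large. For the second, stationarity, Jensen's inequality and \eqref{eq:iterated} give
\[
\int\min(N,s^{-\delta})\,d\nu\leq\int\min(N,c^is^{-\delta}+B)\,d\nu
\]
for all $N$ and $i$. Letting $i\to\infty$ and then $N\to\infty$, we get $\int s^{-\delta}d\nu\leq B$. Now use Markov's inequality.
\end{proof}

Every adjoint semisimple group over a local field is a product of Weil restrictions of absolutely simple groups. So a group $L$ as in Theorem~\ref{theorem:intro-km} admits a proper continuous homomorphism
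\begin{equation}\label{eq:reduction}
L\longrightarrow A_1\times\dots\times A_\ell
\end{equation}
with finite central kernel and with image containing $G_1\times\dots\times G_\ell$, where each pair $G_i\subset A_i$ is of the kind studied above. Discrete subgroups of $L$ have discrete images.

\begin{theorem}\label{theorem:km}
Let $L$ be as in Theorem~\ref{theorem:intro-km}.
\begin{enumerate}
\item There is an identity neighborhood $\Omega\subset L$ such that every discrete subgroup of $L$ has a conjugate meeting $\Omega$ trivially.
\item For every $\varepsilon>0$ there is an identity neighborhood $\Omega_\varepsilon\subset L$ such that every conjugation-invariant probability measure $\nu$ on the discrete subgroups of $L$ satisfies $\nu\{\Gamma:\Gamma\cap\Omega_\varepsilon\neq 1\}<\varepsilon$.
\end{enumerate}
\end{theorem}

\begin{proof}
A small identity neighborhood meets the kernel of \eqref{eq:reduction} trivially. It is therefore enough to treat $L=\prod A_i$, using only conjugation by $\prod G_i$. By Corollary~\ref{cor:effective}, there are compact open subgroups $\Omega_i\subset A_i$ such that every discrete subgroup of $A_i$ has a $G_i$-conjugate meeting $\Omega_i$ trivially. Put $\Omega=\prod\Omega_i$. For a discrete subgroup $\Gamma\subset L$, let $\Gamma_{(i)}$ be the projection to $A_i$ of $\Gamma\cap(A_i\times\prod_{j\neq i}\Omega_j)$. This is a discrete subgroup, and $\Gamma\mapsto\Gamma_{(i)}$ is $G_i$-equivariant. \smallskip

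For (1), choose $\Gamma$ among its conjugates so that the finite group $\Gamma\cap\Omega$ has the least possible order. Suppose that one of its elements has nontrivial $i$th coordinate. Choose $g\in G_i$ with $(g\cdot\Gamma_{(i)})\cap\Omega_i=1$. Every element of $(g\cdot\Gamma)\cap\Omega$ has trivial $i$th coordinate, so it commutes with $g$ and lies in $\Gamma\cap\Omega$. Thus $(g\cdot\Gamma)\cap\Omega$ is a proper subgroup of $\Gamma\cap\Omega$, a contradiction. \smallskip

For (2), take $\Omega_\varepsilon$ to be the product of the subgroups $A_E(r)$ of the factors, with $r$ so small that $\Omega_\varepsilon\subset\Omega$. If $\Gamma\cap\Omega_\varepsilon\neq1$, then $s(\Gamma_{(i)})\leq r$ for some $i$. The law of $\Gamma_{(i)}$ is $G_i$-invariant. By Corollary~\ref{cor:effective}, the probability of this event tends to $0$ with $r$, uniformly in $\nu$.
\end{proof}

In (1) we can take $\Omega$ to be a compact open subgroup. It then embeds in the quotient of $L$ by a conjugate of any given lattice, which proves the last sentence of Theorem~\ref{theorem:intro-km}.

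\section{Subgroups of infinite covolume}

In this section we prove Theorems~\ref{theorem:intro-radius} and \ref{theorem:intro-product}. We assume $\rk_k\bG\geq2$, so that $A=\Aut(X)$. This group has property (T), since its normal cocompact subgroup $G$ does. It has no nontrivial continuous homomorphism to $\mathbf R$, since $G$ is perfect. In particular it is unimodular. \smallskip

Let $\cB$ be the compact space of chambers at infinity, and let $P_A$ be the stabilizer of $\fc$ in $A$. Then $\cB=G/P=A/P_A$. The quotient $P_A/P\cong A/G$ is compact, so $P_A$ is amenable. The group $G_o$ is transitive on $\cB$, and the class of its invariant probability measure $m_\cB$ is preserved by $A$. If $\omega$ is a $P$-invariant measure on a $G$-space and $\fd=g\fc$ with $g\in G$, we write $\omega_\fd=g_*\omega$. Thus $m_o*\omega=\int\omega_\fd\,dm_\cB(\fd)$. \smallskip

We will use two known theorems. The first is due to Furstenberg; for local fields see \cite[Thm.\ 2.16, Cor.\ 5.2]{BS}. The second was proved for real groups by Nevo and Zimmer \cite{NZ}. The form below is the commutative case of \cite[Thm.\ C]{BBH}, applied to $\widetilde\bG(k)$.

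\begin{theorem}\label{theorem:furstenberg}
Every $\mu$-stationary probability measure on a compact metrizable $G$-space has the form $m_o*\omega$ for a $P$-invariant probability measure $\omega$.
\end{theorem}

\begin{theorem}\label{theorem:nz}
Let $\omega$ be a $P$-invariant probability measure on a compact metrizable $G$-space $Z$. Suppose that $m_o*\omega$ is $G$-ergodic and that $\omega$ is not $G$-invariant. Then there are a proper parabolic subgroup $Q\supset P$ of $G$ and a measurable map $\psi\colon Z\to G/Q$ such that, for almost every $\fd\in G/P$, the measure $\psi_*\omega_\fd$ is the point mass at the image of $\fd$ in $G/Q$.
\end{theorem}

\subsection{Fixed points at infinity}

\begin{lemma}\label{lemma:space}
Let $\Gamma\subset A$ be a discrete subgroup of infinite covolume. There is a compact metrizable $A$-space $Y$ which has a $\Gamma$-fixed point and carries no $G$-invariant probability measure.
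\end{lemma}

\begin{proof}
Let $\cV$ be the $A$-orbit of $o$. Join two points of $\cV$, possibly equal, when their distance is at most a constant chosen large enough to make the resulting graph connected. Let $T$ be the operator of averaging over neighbors. It is self-adjoint on $L^2(\Gamma\backslash A)^{A_o}$, which is a space of $\Gamma$-invariant functions on $\cV$. The representation $L^2(\Gamma\backslash A)$ has no nonzero invariant vectors, so by property (T) the spectrum of $T$ does not contain $1$. It does not contain $-1$ because the graph has a loop at every vertex. Choose $\rho$ with $\|T\|<\rho<1$. Then
\[
f_0=\sum_{i\geq0}\rho^{-i}\,T^i\mathbf 1_{\Gamma o}
\]
is a strictly positive $\Gamma$-invariant function with $Tf_0\leq\rho f_0$. \smallskip

Let $Y$ be the set of functions $f\colon\cV\to(0,\infty)$ with $Tf\leq\rho f$, modulo positive scalars. The ratio of the values of such an $f$ at neighboring points is at most the degree of the graph. So $Y$ is compact and metrizable under pointwise convergence of the representatives with $f(o)=1$. The group $A$ acts continuously on $Y$, and $\Gamma$ fixes the class of $f_0$. \smallskip

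If $Y$ carried a $G$-invariant probability measure, then averaging over $A/G$ would give an $A$-invariant one, say $\nu$. The map $g\mapsto\int\log(f(go)/f(o))\,d\nu(f)$ is then a continuous homomorphism $A\to\mathbf R$, so it is zero. Thus $(T\log f)(o)-\log f(o)$ has mean zero. But by Jensen's inequality it is everywhere at most $\log\rho<0$.
\end{proof}

Theorem~\ref{theorem:nz} concerns only the action of $G$, whereas our subgroups lie in $A$ and may meet $G$ trivially. In the next proof we therefore replace $\psi$ by a map which is defined canonically.

\begin{prop}\label{prop:face}
Let $Y$ be a compact metrizable $A$-space with no $G$-invariant probability measure. Let $\omega$ be a $P$-invariant probability measure on $\Sub(A)$ such that almost every subgroup fixes a point of $Y$. Then almost every subgroup stabilizes a nonempty face of $\fc$.
\end{prop}

\begin{proof}
The hypothesis and the conclusion define closed $P_A$-invariant subsets of $\Sub(A)$. After averaging over $P_A/P$, we can therefore assume that $\omega$ is $P_A$-invariant. Consider the compact $A$-space
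\[
Z=\{(H,y)\in\Sub(A)\times Y: H\text{ fixes }y\}.
\]
The probability measures on $Z$ projecting to $\omega$ form a nonempty compact convex set. By amenability, one of them is $P_A$-invariant. From now on $\omega$ denotes this measure on $Z$. \smallskip

The measure $\widetilde\omega=\int\delta_\fd\otimes\omega_\fd\,dm_\cB(\fd)$ on $\cB\times Z$ is quasi-invariant under $A$, and it projects to $m_o*\omega$ on $Z$. Let $(\beta_z)_{z\in Z}$ be its conditional measures on $\cB$. Let $\tau(z)$ be the largest simplex at infinity, possibly empty, which is contained in $\beta_z$-almost every chamber. This defines a Borel map to the compact space of simplices at infinity. By uniqueness of disintegration, for each $g\in A$ the measures $g_*\beta_z$ and $\beta_{gz}$ are equivalent for almost every $z$. Hence $\tau(gz)=g\tau(z)$ almost everywhere. By \cite[Prop.\ B.5]{Zim}, we can alter $\tau$ on a null set so that this identity holds for all $g\in A$ and all $z$ in an $A$-invariant conull Borel set $Z_0$. \smallskip

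We claim that $\tau(z)\neq\emptyset$ almost everywhere. Choose a $G$-invariant Borel map on $Z$ which realizes the ergodic decomposition of $m_o*\omega$, and disintegrate $\omega$ over it. Almost every conditional measure $\omega'$ is $P$-invariant, and the measures $m_o*\omega'$ are the ergodic components. They live on disjoint fibers, so $\beta_z$ can be computed within the component of $z$. No $\omega'$ is $G$-invariant, since it projects to a probability measure on $Y$. Theorem~\ref{theorem:nz} therefore applies to $\omega'$. It says that for almost every $z$ in the component, $\beta_z$ is carried by the chambers containing the nonempty simplex $\psi(z)\in G/Q$. This proves the claim. \smallskip

The set $\{(\fd,z):z\in Z_0,\ \emptyset\neq\tau(z)\subset\fd\}$ is thus $A$-invariant and $\widetilde\omega$-conull. Since $A$ is transitive on $\cB$, its fiber over $\fc$ is $\omega$-conull. If $z=(H,y)$ lies in this fiber, then $H$ fixes $z$, so it stabilizes the face $\tau(z)$ of $\fc$.
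\end{proof}

\begin{lemma}\label{lemma:rational-point}
For every nonempty face $\tau$ of $\fc$ there is a nonzero dominant cocharacter $\xi$ of $\bS$ such that the stabilizer of $\tau$ in $A$ fixes $\eta_\xi$.
\end{lemma}

\begin{proof}
The stabilizer of $\tau$ in $G$ fixes $\tau$ pointwise. After multiplication by an element of this group, any element of $A$ stabilizing $\tau$ also stabilizes $\fc$ and the apartment of $\bS$. Such elements act on the cocharacter lattice of $\bS$ through a finite group preserving the cone over $\tau$, compatibly with their action at infinity. Take $\xi$ to be the sum of the orbit of a nonzero cocharacter in this cone.
\end{proof}

\begin{lemma}\label{lemma:recurrence}
Let $\xi$ be a nonzero dominant cocharacter of $\bS$, and let $\omega$ be a finite measure on $\Cl(A)$ invariant under conjugation by $P$. Suppose that almost every $\Sigma\in\Cl(A)$ is discrete and consists of elements fixing $\eta_\xi$. Then $\Sigma\subset\{1\}$ almost everywhere.
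\end{lemma}

\begin{proof}
Put $x_n=a_\xi^no$. If $h$ fixes $\eta_\xi$, then $d(x_n,hx_n)$ is convex in $n$ and bounded as $n\to+\infty$, so it is non-increasing. Hence the finite sets
\[
\Sigma_{n,R}=\{h\in\Sigma:d(x_n,hx_n)\leq R\}
\]
increase with $n$. By invariance of $\omega$ under $a_\xi$, the distribution of the cardinality of $\Sigma_{n,R}$ does not depend on $n$. So for almost every $\Sigma$ and all rational $R$, the set $\Sigma_{n,R}$ is independent of $n\in\mathbf Z$. For such a $\Sigma$, each $h\in\Sigma$ has constant displacement along the $x_n$, and so it fixes $\eta_\xi^-$. \smallskip

Now use the invariance of $\omega$ under a countable dense subgroup of $U$. For almost every $\Sigma$, every $h\in\Sigma$ fixes $U\eta_\xi^-$ pointwise. This set is dense in $G\eta_\xi^-$, since $UP^-$ is dense in $G$. The pointwise stabilizer of $G\eta^-_\xi$ in $A$ is normalized by $G$ and does not contain $G$, so it is trivial by \eqref{eq:monolith}.
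\end{proof}

\subsection{Random conjugates}

Put $\mu_N=\frac1N\sum_{i=0}^{N-1}\mu^{*i}$.

\begin{theorem}\label{theorem:escape}
Let $\Gamma\subset A$ be a discrete subgroup of infinite covolume, let $\Theta$ be any left coset of $\Gamma$ in $A$, and let $K\subset A$ be compact. Then
\[
\lim_{N\to\infty}\mu_N\{g\in G:(g\cdot\Theta)\cap K\subset\{1\}\}=1.
\]
\end{theorem}

\begin{proof}
First let $\Theta=\Gamma$. By \eqref{eq:iterated} there is $C'$ such that, for all $N$ and all $r<1$,
\begin{equation}\label{eq:tight}
\mu_N\{g:(g\cdot\Gamma)\cap A_E(r)\neq1\}\leq C'r^\delta.
\end{equation}
Let $\nu$ be a weak limit point of the measures $\mu_N*\delta_\Gamma$ on $\Sub(A)$. It is $\mu$-stationary. Meeting $A_E(r)-\{1\}$ is an open condition, so \eqref{eq:tight} shows that $\nu$-almost every subgroup is discrete. Let $Y$ be as in Lemma~\ref{lemma:space}. Having a fixed point in $Y$ is a closed, conjugation-invariant condition, so it too holds $\nu$-almost everywhere. \smallskip

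Write $\nu=m_o*\omega$ as in Theorem~\ref{theorem:furstenberg}. Both properties hold $\omega$-almost everywhere. By Proposition~\ref{prop:face} and Lemma~\ref{lemma:rational-point}, $\omega$ is carried by a finite union of $P$-invariant sets of the form $\{H:H\text{ fixes }\eta_\xi\}$. Applying Lemma~\ref{lemma:recurrence} to the restriction of $\omega$ to each of them, we find that $\omega$ is the point mass at the trivial subgroup. So is $\nu$. Consequently the $\mu_N$-probability that $g\cdot\Gamma$ meets the compact set $K-A_E(r)$ tends to $0$ for every $r$. Together with \eqref{eq:tight}, this proves the theorem for $\Theta=\Gamma$. \smallskip

Now let $\Theta\neq\Gamma$, and let $\nu$ be a weak limit point of the measures $\mu_N*\delta_\Theta$ on $\Cl(A)$. Let $O\subset A$ be compact and open. Containing two distinct points of $O$ is an open condition on $\Cl(A)$. If $g\cdot\Theta$ satisfies it, then $g\cdot\Gamma$ meets $O^{-1}O$ nontrivially. So by the case already proved, $\nu$-almost every set has at most one point. The second bound in \eqref{eq:iterated} shows that the open condition of meeting $A_\fg(r)$ has $\nu$-measure $O(r^\delta)$. Hence $\nu$-almost no set contains $1$. \smallskip

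Again write $\nu=m_o*\omega$. The restriction of $\omega$ to the nonempty sets is a finite measure on $A-\{1\}$, invariant under conjugation by $P$. By Poincar\'e recurrence, for almost every $h$ the elements $a^{-n}ha^n$ return to a compact set for infinitely many $n>0$. Then $d(a^no,ha^no)$ is bounded along a sequence $n\to+\infty$, so $h$ fixes $\eta_\lambda$. Lemma~\ref{lemma:recurrence} shows that this finite measure is zero. Thus $\nu$ is the point mass at the empty set. Since meeting $K$ is a closed condition, the theorem follows.
\end{proof}

\begin{cor}\label{cor:radius}
Let $\Gamma\subset\Aut(X)$ be a discrete subgroup of infinite covolume. For every $R>0$ there is a vertex $x\in X$ such that $d(x,\gamma x)>R$ for all $\gamma\in\Gamma-\{1\}$.
\end{cor}

\begin{proof}
Apply Theorem~\ref{theorem:escape} with $\Theta=\Gamma$ and $K=\{h\in A:d(o,ho)\leq R\}$, and take $x=g^{-1}o$.
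\end{proof}

\subsection{Products}

\begin{theorem}\label{theorem:product}
Let $A'$ be a totally disconnected locally compact group, and let $\Gamma\subset A\times A'$ be a discrete subgroup with dense projection to $A'$. Exactly one of the following holds.
\begin{enumerate}
\item $\Gamma$ is a lattice in $A\times A'$.
\item For every compact $K\subset A\times A'$ there is $g\in G$ with $(g\cdot\Gamma)\cap K\subset\Gamma\cap A'$.
\end{enumerate}
The same is true if $g$ is allowed to range over $A$ in (2).
\end{theorem}

\begin{proof}
Choose a compact open subgroup $\Omega'\subset A'$, and let $\Gamma_1$ be the projection of $\Gamma\cap(A\times\Omega')$ to $A$. It is discrete. By density we have $\Gamma(A\times\Omega')=A\times A'$. Therefore $\Gamma$ is a lattice if and only if $\Gamma\cap(A\times\Omega')$ is a lattice in $A\times\Omega'$, and this holds if and only if $\Gamma_1$ is a lattice in $A$. \smallskip

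Suppose that (2) holds with $g\in A$. Then every compact subset of $A$ embeds in the quotient of $A$ by some conjugate of $\Gamma_1$. So $\Gamma_1$ has infinite covolume, and (1) fails. \smallskip

Conversely, suppose that $\Gamma_1$ has infinite covolume, and let $K$ be compact. By density there are finitely many elements $(\gamma_i,\gamma_i')\in\Gamma$ and a compact set $K_1\subset A$ such that $K\subset K_1\times\bigcup_i\gamma_i'\Omega'$. An element of $\Gamma$ with second coordinate in $\gamma_i'\Omega'$ has first coordinate in $\gamma_i\Gamma_1$. By Theorem~\ref{theorem:escape}, a single $g\in G$ satisfies $(g\cdot(\gamma_i\Gamma_1))\cap K_1\subset\{1\}$ for all $i$. Every element of $(g\cdot\Gamma)\cap K$ then has trivial first coordinate. It commutes with $g$, so it lies in $\Gamma\cap A'$.
\end{proof}

We finish with the application to semisimple groups, under a slightly weaker hypothesis than in the introduction. We write $\bL(k)^+$ for the image in $\bL(k)$ of the $k$-points of the simply connected cover of $\bL$.

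\begin{cor}\label{cor:semisimple}
Let $L=\prod_{i=1}^\ell\bL_i(k_i)$, where $\bL_i$ is a connected, isotropic, almost simple group over a non-archimedean local field $k_i$, and suppose $\rk_{k_1}\bL_1\geq2$. Let $\Gamma\subset L$ be a discrete subgroup such that the closure of its projection to $\prod_{i\geq2}\bL_i(k_i)$ contains $\prod_{i\geq2}\bL_i(k_i)^+$. If $\Gamma$ is not a lattice, then for every compact $K\subset L$ some conjugate of $\Gamma$ meets $K$ only in central elements.
\end{cor}

\begin{proof}
Let $\overline\Gamma$ be the image of $\Gamma$ under \eqref{eq:reduction}, and let $A'$ be the closure of its projection to $\prod_{i\geq2}A_i$. Then $A'$ contains the normal cocompact subgroup $\prod_{i\geq2}G_i$. If $\overline\Gamma$ were a lattice in $A_1\times A'$, it would be a lattice in $\prod_iA_i$, hence in the closed image of $L$, and $\Gamma$ would be a lattice in $L$. So the second alternative of Theorem~\ref{theorem:product} holds. The conjugating elements lie in $G_1$ and therefore lift to $L$. \smallskip

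Since the kernel of \eqref{eq:reduction} is central, it remains to show that $N=\overline\Gamma\cap A'$ is trivial. This group is discrete and is normalized by a dense subgroup of $A'$, so it is normal in $A'$. For $i\geq2$, the group $N\cap G_i$ is a discrete normal subgroup of the non-discrete simple group $G_i$, so it is trivial. Hence $N$ centralizes $G_i$ for every $i\geq2$, and $N=1$.
\end{proof}

\begin{thebibliography}{GLM22}

\bibitem[BBH23]{BBH} U. Bader, R. Boutonnet, and C. Houdayer, \emph{Charmenability of higher rank arithmetic groups}, Ann. H. Lebesgue \textbf{6} (2023); arXiv:2112.01337.

\bibitem[BCL19]{BCL} U. Bader, P.-E. Caprace, and J. L\'ecureux, \emph{On the linearity of lattices in affine buildings and ergodicity of the singular Cartan flow}, J. Amer. Math. Soc. \textbf{32} (2019); arXiv:1608.06265.

\bibitem[BGL24]{BGL} U. Bader, T. Gelander, and A. Levit, \emph{Spectral gap for products and a strong normal subgroup theorem}, arXiv:2411.07033.

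\bibitem[BS06]{BS} U. Bader and Y. Shalom, \emph{Factor and normal subgroup theorems for lattices in products of groups}, Invent. Math. \textbf{163} (2006).

\bibitem[BH21]{BH} R. Boutonnet and C. Houdayer, \emph{Stationary characters on lattices of semisimple Lie groups}, Publ. Math. IH\'ES \textbf{133} (2021).

\bibitem[EM04]{EM} A. Eskin and G. Margulis, \emph{Recurrence properties of random walks on finite volume homogeneous manifolds}, in Random walks and geometry, de Gruyter, 2004.

\bibitem[FG23]{FG} M. Fr\k{a}czyk and T. Gelander, \emph{Infinite volume and infinite injectivity radius}, Ann. of Math. \textbf{197} (2023); arXiv:2101.00640.

\bibitem[Gel18]{Gel} T. Gelander, \emph{Kazhdan--Margulis theorem for invariant random subgroups}, Adv. Math. \textbf{327} (2018); arXiv:1510.05423.

\bibitem[GLM22]{GLM} T. Gelander, A. Levit, and G. Margulis, \emph{Effective discreteness radius of stabilisers for stationary actions}, Michigan Math. J. \textbf{72} (2022); arXiv:2103.11875.

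\bibitem[Gil02]{Gille} P. Gille, \emph{Unipotent subgroups of reductive groups in characteristic $p>0$}, Duke Math. J. \textbf{114} (2002).

\bibitem[KM68]{KM} D. Kazhdan and G. Margulis, \emph{A proof of Selberg's hypothesis}, Mat. Sb. \textbf{75} (1968).

\bibitem[KT07]{KT} D. Kleinbock and G. Tomanov, \emph{Flows on $S$-arithmetic homogeneous spaces and applications to metric Diophantine approximation}, Comment. Math. Helv. \textbf{82} (2007).

\bibitem[Lub91]{Lub} A. Lubotzky, \emph{Lattices in rank one Lie groups over local fields}, Geom. Funct. Anal. \textbf{1} (1991).

\bibitem[Mar91]{Mar} G. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem[NZ02]{NZ} A. Nevo and R. Zimmer, \emph{A structure theorem for actions of semisimple Lie groups}, Ann. of Math. \textbf{156} (2002).

\bibitem[Rag89]{Rag} M. S. Raghunathan, \emph{Discrete subgroups of algebraic groups over local fields of positive characteristics}, Proc. Indian Acad. Sci. Math. Sci. \textbf{99} (1989).

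\bibitem[SG09]{SG} A. Salehi Golsefidy, \emph{Lattices of minimum covolume in Chevalley groups over local fields of positive characteristic}, Duke Math. J. \textbf{146} (2009).

\bibitem[Wei09]{Weiss} R. Weiss, \emph{The structure of affine buildings}, Ann. of Math. Studies 168, Princeton University Press, 2009.

\bibitem[Zim84]{Zim} R. Zimmer, \emph{Ergodic theory and semisimple groups}, Birkh\"auser, 1984.

\end{thebibliography}

\end{document}
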